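\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{exam}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}

\title{Scattering rigidity of projective structures on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
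\maketitle

\begin{abstract}
We prove that a projective structure on a compact surface with strictly convex boundary and no trapped geodesics is determined, up to a diffeomorphism fixing the boundary, by the points and directions at which its unparametrised geodesics enter and leave the surface. The structure need not be metrisable or analytic, and conjugate points are allowed. We also prove a local version, which uses only the short geodesics near one boundary point. For simple surfaces, it follows that a bijection between the boundaries extends to a projective isomorphism if and only if it preserves cross-ratios. Rigidity can fail when there are trapped geodesics, and it fails for general families of curves.
\end{abstract}

\section{Introduction}

A geometric structure on a manifold with boundary is said to be \emph{scattering rigid} if it can be recovered, up to a diffeomorphism fixing the boundary, from the points and directions at which its geodesics enter and leave the manifold. The diffeomorphisms fixing the boundary form the gauge group of this inverse problem, as they do for the anisotropic Calder\'on problem. With the latter in mind, Borthwick and Kamran~\cite{BK} studied their action on projective structures. They showed that a projective transformation is determined by its restriction to the boundary, unless the boundary is totally geodesic. This is a uniqueness theorem for isomorphisms. In the present paper we prove the corresponding existence theorem for surfaces: we determine which maps between boundaries extend to isomorphisms, and thereby solve the inverse problem itself.

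For Riemannian metrics the problem goes back to Michel~\cite{Mi}. Pestov and Uhlmann~\cite{PU} proved that a simple metric on a surface is determined by its boundary distance function. Here \emph{simple} means that the boundary is strictly convex and that there are no trapped geodesics and no conjugate points. Wen~\cite{We} showed that the lengths of the geodesics are not needed, and simple magnetic systems on surfaces were treated in~\cite{DPSU}. In dimension at least three, Stefanov, Uhlmann and Vasy~\cite{SUV} proved a local theorem near a strictly convex boundary point, and a global one in the presence of a convex foliation. Their method does not apply to surfaces.

Entry and exit directions do not depend on how the geodesics are parametrised. The object to which they are attached is therefore a \emph{projective structure}, that is, a class $[\nabla]$ of torsion-free affine connections with the same unparametrised geodesics. A generic projective structure on a surface does not come from a metric~\cite{BDE}. It provides neither lengths nor a conformal class, whereas the proof in~\cite{PU} proceeds by recovering the conformal class from a Dirichlet-to-Neumann map. The closest result for projective structures that we know of is the theorem of LeBrun and Mason~\cite{LM} that a Zoll projective structure on $\R\mathrm{P}^2$ is the standard one.

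We now formulate the problem. All objects are smooth, up to the boundary when there is one. A \emph{projective surface} is a surface with a projective structure.

\begin{defi}\label{DefConvex}
A closed subset $K$ of a projective surface is \emph{strictly convex at} $o\in K$ if there is a function $\rho$ defined near $o$, with $\rho(o)=0$, $\dd\rho(o)\neq0$ and $\rho\geq0$ on $K$, such that $(\rho\circ\gamma)''(0)<0$ for the geodesic $\gamma$ with $\gamma(0)=o$ tangent to $\ker\dd\rho$. The boundary of a projective surface $M$ is \emph{strictly convex} at $o$ if this inequality holds for a boundary defining function.
\end{defi}

A compact projective surface $M$ with strictly convex boundary is \emph{non-trapping} if every geodesic, followed in either direction, reaches $\partial M$. A geodesic segment with both ends on $\partial M$ is called a \emph{chord}.

\begin{defi}
The \emph{scattering relation} of $M$ is the involution that exchanges the tangent lines at the two ends of each chord. A \emph{boundary identification} of $M_1$ with $M_2$ is a bundle isomorphism $\iota:TM_1|_{\partial M_1}\to TM_2|_{\partial M_2}$ that covers a diffeomorphism $f:\partial M_1\to\partial M_2$, equals $\dd f$ on $T\partial M_1$, and takes inward vectors to inward vectors.
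\end{defi}

Our main result is the following.

\begin{theo}\label{ThmGlobal}
Let $M_1$ and $M_2$ be compact non-trapping projective surfaces with strictly convex boundary. A boundary identification $\iota$ intertwines their scattering relations if and only if there is a projective diffeomorphism $\phi:M_1\to M_2$ with $\dd\phi=\iota$ along $\partial M_1$.
\end{theo}

The diffeomorphism $\phi$ is unique by~\cite[Theorem 1.1]{BK}. The same method gives a local statement, in which nothing is assumed away from one boundary point.

\begin{theo}\label{ThmLocal}
Let $\iota$ be a boundary identification of two projective surfaces, defined near $o\in\partial M_1$, and let the boundaries be strictly convex at $o$ and $f(o)$. Suppose that $\iota$ intertwines the scattering relations on all lines in some neighbourhood of $T_o\partial M_1$. Then there is a projective diffeomorphism $\phi$ from a neighbourhood of $o$ in $M_1$ onto a neighbourhood of $f(o)$ in $M_2$, with $\dd\phi=\iota$ along the boundary.
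\end{theo}

One may wonder whether the tangent spaces along the boundary must be identified in advance. This is unnecessary when $M$ is \emph{simple}, by which we mean here that it is as in Theorem~\ref{ThmGlobal} and that, for each $s\in\partial M$, the map sending a line at $s$ to the other end of its chord (and the tangent line to $s$) is a diffeomorphism onto $\partial M$. Four boundary points then determine four lines at $s$. We denote the cross-ratio of these lines by $[t_1,t_2,t_3,t_4]_s$.

\begin{coro}\label{CorCrossRatio}
A bijection $f$ between the boundaries of two simple projective surfaces extends to a projective diffeomorphism if and only if
\[
[f(t_1),f(t_2),f(t_3),f(t_4)]_{f(s)}=[t_1,t_2,t_3,t_4]_s
\]
for all boundary points $s$ and all distinct boundary points $t_1,\dots,t_4$.
\end{coro}

To our knowledge Theorem~\ref{ThmGlobal} is new even for simple projective surfaces. Applied to Levi-Civita connections, it contains the theorems of Pestov--Uhlmann and of Wen, without the hypothesis on conjugate points. It also applies to Lorentzian metrics and to Weyl structures (Section~\ref{Examples}). In Section~\ref{NonRigidity} we show that neither the non-trapping condition nor the projective nature of the family of curves can be dropped. The method is two-dimensional, and we make no claim in higher dimensions.

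The proof takes place in the twistor space of the projective structure, a complex surface introduced in~\cite{DV,OR}. The idea of collapsing its boundary onto a totally real surface of geodesics is due to LeBrun and Mason~\cite{LM}. Bohr and Paternain~\cite{BP} brought twistor spaces into the study of inverse problems. For Riemannian metrics, Bohr, Monard and Paternain constructed local collapsing maps~\cite{BMP1} and proved a rigidity theorem for biholomorphisms of the twistor spaces of simple surfaces~\cite{BMP2}. In Section~\ref{Structures} we construct local collapsing maps for every projective structure. The main new step, in Section~\ref{Proof}, is a unique continuation theorem for holomorphic first integrals across a strictly convex curve. An area inequality then shows that the resulting holomorphic map of twistor spaces comes from a map of the surfaces.

Throughout, $D\subset\C$ is the open unit disc. Local coordinates on a surface are written $z=x+iy$, with $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$. The letter $B$ denotes a coordinate disc centred at $0$, which we shrink when necessary.

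\section{Projective structures on surfaces}\label{Structures}

This section is local, and concerns surfaces without boundary.

\subsection{Geodesics and contact equivalences}

Let $P$ be the bundle of tangent lines of a projective surface, with fibres $P_z$. In a chart, describe oriented directions by an angle $\theta$ and parametrise geodesics by Euclidean arc length. They lift to the integral curves of
\[
F=\cos\theta\,\partial_x+\sin\theta\,\partial_y+\lambda V,\qquad V=\partial_\theta,\qquad \lambda=-\langle\Gamma(e^{i\theta},e^{i\theta}),ie^{i\theta}\rangle,
\]
where $\Gamma$ stands for the Christoffel symbols of any connection in the class. Thus $\lambda$ is a homogeneous cubic in $(\cos\theta,\sin\theta)$. The bundle $P$ is the quotient by $\theta\mapsto\theta+\pi$, which changes $F$ into $-F$. With $F^\perp=-\sin\theta\,\partial_x+\cos\theta\,\partial_y$ we have
\begin{equation}\label{Bracket}
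[F,V]=-F^\perp-(V\lambda)V.
\end{equation}
We call the span of $F$ the \emph{geodesic line field} and its leaves \emph{orbits}. The span of $F$ and $V$ is the canonical contact distribution of $P$. A \emph{first integral} is a complex function $w$ on an open subset of $P$ with $Fw=0$.

\begin{defi}
A \emph{contact equivalence} between two projective surfaces is a diffeomorphism between open subsets of their bundles $P$ that preserves the geodesic line fields and the contact distributions.
\end{defi}

The lift of a projective diffeomorphism is a contact equivalence. Conversely, suppose that a contact equivalence $\Phi$ maps fibres into fibres, so that it covers a local diffeomorphism $\phi$. The contact plane at a line $\ell$ projects onto $\ell$, hence $\Phi(\ell)=\dd\phi(\ell)$. Since $\Phi$ preserves orbits, $\phi$ is projective.

\begin{lemm}\label{LemLambda}
Let $g$ be a submersion from an open subset of $P$ to a surface $\G$, whose kernel is the geodesic line field. Then $\Lambda=(g,[g_*V])$ is a local diffeomorphism to the bundle of tangent lines of $\G$. If $g_1,g_2$ are such submersions for two projective surfaces, with the same target, then every local branch of $\Lambda_2^{-1}\circ\Lambda_1$ is a contact equivalence. Every contact equivalence $\Phi$ with $g_2\circ\Phi=g_1$ satisfies $\Lambda_2\circ\Phi=\Lambda_1$.
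\end{lemm}

\begin{proof}
The derivative of $g_*V$ along an orbit is $g_*[F,V]$, which is independent of $g_*V$ by~\eqref{Bracket}. The line $[g_*V]$ therefore turns with non-zero speed, and $\Lambda$ is a local diffeomorphism. The other assertions hold because the contact plane is the preimage of this line under $g_*$.
\end{proof}

\subsection{The twistor space}

Put $\zeta=e^{2i\theta}$, so that $P|_B=B\times\partial D$. On functions on $P|_B$ the operator $e^{i\theta}F$ acts as
\begin{equation}\label{DefL}
L=\bar\partial+\zeta\,\partial+q(z,\zeta)\,\partial_\zeta,\qquad q=2ie^{3i\theta}\lambda=q_0+q_1\zeta+q_2\zeta^2+q_3\zeta^3,
\end{equation}
where the $q_j$ are functions of $z$ (compare~\cite{MP}). It is here that we use the fact that the curves are the geodesics of a connection.

Formula~\eqref{DefL} defines $L$ on all of $B\times\Dbar$. On $B\times D$, the commuting vector fields $L$ and $\partial_{\bar\zeta}$ span the $(0,1)$-vectors of a complex structure, and this complex surface is the \emph{twistor space} over $B$. Its $(1,0)$-forms are spanned by
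\[
\vartheta_1=\dd z-\zeta\,\dd\bar z,\qquad \vartheta_2=\dd\zeta-q\,\dd\bar z.
\]

Write a function on $P|_B$ as $w=\sum_k w_k(z)\zeta^k$, and let $w_+$ and $w_-$ be the sums over $k\geq0$ and $k<0$. We say that $w$ is \emph{fibrewise holomorphic} at $z$ if $w_-(z,\cdot)=0$. Let $\Hol(B)$ be the Fr\'echet space of smooth functions on $\overline B\times\Dbar$ that are holomorphic in $\zeta$; it is preserved by $L$. A smooth, fibrewise holomorphic first integral over $\overline B$ extends to an element of $\Hol(B)$ killed by $L$, and hence to a holomorphic function on the twistor space. An orientation-preserving linear map acts on $\zeta$ by an automorphism of $D$, so the lifts of orientation-preserving diffeomorphisms respect fibrewise holomorphy.

The next lemma adapts the use made of the normal operator in~\cite{PU}.

\begin{lemm}\label{LemSolve}
If $B$ is small enough, $L:\Hol(B)\to\Hol(B)$ is surjective.
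\end{lemm}

\begin{proof}
Fix a small $T>0$. Let $B'$ be a disc so small that every geodesic $\gamma_{z,\theta}(t)$ starting in $B'$ is outside $B'$ for $T/2\leq|t|\leq T$. We shall take $\overline B\subset B'$.

Let $f\in\Hol(B)$. Extend $e^{-i\theta}f|_P$ to a smooth function with compact support over $B'$, and integrate it along the flow of $F$ from time $-T$ to time $0$. This solves $Fw=e^{-i\theta}f$ over $B$. Both $F$ and $e^{-i\theta}f$ are odd under $\theta\mapsto\theta+\pi$, so we may replace $w$ by its even part. Then $w$ is a function on $P$, and $Lw=f$. By~\eqref{DefL}, $Lw_-$ contains only powers $\zeta^k$ with $k\leq1$, while $Lw_-=f-Lw_+$ contains only powers with $k\geq0$. Hence $f-Lw_+=a(z)+b(z)\zeta$, and it is enough to solve $Lu=a+b\zeta$ in $\Hol(B)$.

If $w$ is a first integral, the same argument gives
\[
Lw_+=(\bar\partial w_0+q_0w_1)+q_3w_{-1}\zeta .
\]
Suppose that we can choose the first integral $w$ so that
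\begin{equation}\label{EqR}
Rw:=\partial(\bar\partial w_0+q_0w_1)-\bar\partial(q_3w_{-1})=\partial a-\bar\partial b\quad\text{on }\overline B.
\end{equation}
Then the form $(a-\bar\partial w_0-q_0w_1)\,\dd\bar z+(b-q_3w_{-1})\,\dd z$ is closed. If $h(z)$ is a primitive of it, $u=w_++h$ solves $Lu=a+b\zeta$.

To solve~\eqref{EqR}, take $w=Iv$, where $v\in C_c^\infty(B')$ and $Iv(z,\theta)=\int_{-T}^Tv(\gamma_{z,\theta}(t))\,\dd t$. This is a first integral on $P|_{B'}$. In the signed polar coordinates defined by $\gamma_{z,\theta}(t)=z+re^{i\omega}$, its Fourier coefficients are
\[
(Iv)_k(z)=\int_0^{2\pi}\!\!\int_\R a_k(z,r,\omega)\,v(z+re^{i\omega})\,\dd r\,\dd\omega,
\]
with $a_k$ smooth and $a_0(z,0,\omega)=1/2\pi$. Operators of this form are classical pseudodifferential operators of order $-1$, and the one with $k=0$ is elliptic~\cite[Section 4]{FSU}. It follows that $RI$ is elliptic of order $1$ on $B'$.

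Let $Q$ be a properly supported parametrix, so that $RIQ=1+S$ with $S$ smoothing. Choose $\chi\in C_c^\infty(B')$, equal to $1$ near $0$, with $0\le\chi\le1$ and with such small support that $\chi S\chi$ has norm less than $1$ on $L^2$. Let $B$ be a disc on whose closure $\chi=1$. For $h_1\in C_c^\infty(B')$, the solution $h_2$ of $(1+\chi S\chi)h_2=h_1$ is smooth, and $v=Q(\chi h_2)$ satisfies $RIv=h_1$ on $\overline B$. Taking for $h_1$ an extension of $\partial a-\bar\partial b$ solves~\eqref{EqR}.
\end{proof}

\subsection{Collapsing the geodesics}

Let $E\subset\C^2$ be an embedded totally real surface, with unit tangent bundle $SE$. Near a compact subset of $E$, the map
\[
(e,\xi,s)\longmapsto e+is\xi,\qquad (e,\xi)\in SE,\quad 0\leq s<s_0,
\]
defines polar coordinates about $E$. We write $\widehat E=SE\times[0,s_0)$, and identify the part where $s>0$ with its image in $\C^2$. We shall use the following observation several times.

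\medskip\noindent
$(\ast)$\ \ \emph{Let $f(a,r)\in\C^2$ be smooth for $r\geq0$, with $f(a,0)\in E$ and $\partial_rf(a,0)=i\xi(a)$, where $\xi(a)$ is a non-zero tangent vector to $E$. Then, for small $r$, $f$ lifts to a smooth map $\widehat f$ into $\widehat E$, with $\widehat f(a,0)=(f(a,0),\xi/|\xi|,0)$ and $\partial_rs=|\xi|$ at $r=0$.}
\medskip

\noindent Indeed, the component of $f$ normal to $E$ is $r$ times a smooth vector that does not vanish at $r=0$.

\begin{prop}\label{PropChart}
There are a disc $B$, a map $\Psi\in\Hol(B)^2$ with $L\Psi=0$, and an embedded totally real surface $E\subset\C^2$ with the following properties.
\begin{enumerate}
\item $\Psi$ restricts to a submersion $P|_B\to E$ whose kernel is the geodesic line field. Every first integral defined near $P_0$ is, near $P_0$, the pullback of a smooth function on $E$.
\item On a neighbourhood of $P_0$ in $B\times\Dbar$, the map $\Psi$ lifts to a diffeomorphism $\widehat\Psi$ onto an open subset of $\widehat E$. On $P$ we have $\widehat\Psi=(\Psi,V\Psi/|V\Psi|,0)$.
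\item $\Psi$ is a biholomorphism from the twistor space $B\times D$ onto an open subset of $\C^2$.
\end{enumerate}
\end{prop}

\begin{proof}
The equation $\bar\partial u=-\zeta\,\partial u-q\,\partial_\zeta u$ determines a formal power series in $z$ and $\bar z$, with coefficients polynomial in $\zeta$, from its terms independent of $\bar z$. Take these terms to be $\zeta$ and $z$ in turn. By Borel's lemma we obtain $\Psi_0\in\Hol(B)^2$ such that $L\Psi_0$ vanishes to infinite order at $z=0$, and
\[
\Psi_0=(\zeta,0),\qquad \partial\Psi_0=(0,1)\qquad\text{at }z=0.
\]
Let $\chi$ be a cutoff function equal to $1$ near $0$. Then $\chi(z/\eps)L\Psi_0\to0$ in $\Hol(B)^2$ as $\eps\to0$. By Lemma~\ref{LemSolve} and the open mapping theorem, there are $u_\eps\to0$ in $\Hol(B)^2$ with $Lu_\eps=\chi(z/\eps)L\Psi_0$. Put $\Psi=\Psi_0-u_\eps$ for a small $\eps$, and shrink $B$. Then $L\Psi=0$, the map $\Psi(0,\cdot)$ is injective on $\Dbar$, and the vectors $\partial\Psi$ and $\partial_\zeta\Psi$ are independent over $\C$ on $B\times\Dbar$. Moreover
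\begin{equation}\label{dPsi}
\dd\Psi=\partial\Psi\,\vartheta_1+\partial_\zeta\Psi\,\vartheta_2 .
\end{equation}

On $P$ we have $\vartheta_1(V)=0$, $\vartheta_1(F^\perp)\neq0$ and $\vartheta_2(V)\neq0$. Hence $V\Psi$ and $F^\perp\Psi$ are independent over $\C$. Let $\Sigma\subset P$ be a thin band containing the circle $P_0$ and transverse to the orbits. Then $\Psi|_\Sigma$ is a totally real immersion. It is injective on $P_0$, and therefore an embedding if $\Sigma$ is thin enough. Put $E=\Psi(\Sigma)$. Every point near $P_0$ is joined to $\Sigma$ by a short piece of orbit, and this gives (1).

Write $\zeta=e^{2i(\theta+ir)}$ with $r\geq0$. Then $\partial_r\Psi=iV\Psi$, so $(\ast)$ provides the lift $\widehat\Psi$. By Lemma~\ref{LemLambda} it is a local diffeomorphism along $P_0$. It is also injective on $P_0$, which gives (2).

By~\eqref{dPsi}, $\Psi$ is a local biholomorphism on $B\times D$. Suppose that it is not injective however small $B$ is. Then there are pairs of distinct points with the same image whose base points tend to $0$. Since $\Psi(0,\cdot)$ is injective, along a subsequence both points converge to the same point $(0,\zeta)$. This contradicts local injectivity if $|\zeta|<1$, and (2) if $|\zeta|=1$.
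\end{proof}

\section{Proof of the rigidity theorems}\label{Proof}

Both theorems rest on the following unique continuation property.

\begin{prop}\label{PropKey}
Let $\Phi$ be a contact equivalence defined on a neighbourhood of a fibre $P_o$, and let $K$ be a closed set that is strictly convex at $o$. If $\Phi$ maps $P_z$ into a fibre for all $z\notin K$ near $o$, then it does so for all $z$ near $o$.
\end{prop}

We need two further statements, one to begin the continuation and one to ensure that it does not stop.

\begin{lemm}\label{LemJet}
Let $[\nabla_1]$ and $[\nabla_2]$ be projective structures on a collar of an arc or a circle. Suppose that the boundary is strictly convex for both, and that their scattering relations agree on all lines close to the tangent lines. Then there is a diffeomorphism $\chi$ between neighbourhoods of the boundary, equal to the identity to first order along the boundary, such that $\chi_*[\nabla_1]$ and $[\nabla_2]$ agree to infinite order along the boundary.
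\end{lemm}

\begin{lemm}\label{LemPoint}
Let $M$ be a compact non-trapping projective surface with strictly convex boundary, contained in a larger projective surface. Then every non-empty compact set $K\subset M$ is strictly convex at some point.
\end{lemm}

We first show how these three statements imply the theorems. Choose collars in which $\iota$ is the identity, and adjust them by Lemma~\ref{LemJet}. Extend the structure of $M_2$ smoothly to an exterior collar $U=\{-y_0<y<0\}$. The \emph{same} structure on $U$ then extends that of $M_1$ smoothly. We take $y_0$ so small that all the curves $y=\text{const}$ in $\overline U$ are strictly convex. A geodesic that leaves $M_j$ then crosses $U$ without returning.

\begin{proof}[Proof of Theorem~\ref{ThmLocal}]
Let $\ell\in P_o$. At least one half of the geodesic tangent to $\ell$ starts out in $U$. Choose a small surface $\G\subset P|_U$ transverse to that half of the orbit. Let $g_j$ be the projection of a neighbourhood of $\ell$ to $\G$ along the orbits of the $j$-th structure. The two structures agree on $\overline U$, so $\Lambda_1(\ell)=\Lambda_2(\ell)$. By Lemma~\ref{LemLambda}, $\Lambda_2^{-1}\circ\Lambda_1$ is a germ of a contact equivalence fixing $\ell$.

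This germ does not change when $\G$ is moved along the orbit over $U$. If $\ell$ is tangent to the boundary, both halves of the geodesic lie in $U$, and they give the same germ because the scattering relations agree. The germs therefore fit together to form a contact equivalence $\Phi$ near $P_o$. A line over $U$ close to $\ell$ is joined to one of the transversals by a piece of orbit lying over $U$. Hence $\Phi$ is the identity over $U$.

By Proposition~\ref{PropKey}, applied with $K=M_1$, the map $\Phi$ is the lift of a projective diffeomorphism $\phi$ near $o$. Since $\phi$ is the identity on $U$, it has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmGlobal}]
The condition is clearly necessary. To prove that it is sufficient, put $N_j=M_j\cup U$. Let $\G$ be the surface of oriented directions at the outer edge $\{y=-y_0\}$ that point strictly inwards; it is the same for $j=1,2$. Every oriented geodesic of $N_j$ enters through an element of $\G$. This defines a submersion $g_j$ from the bundle of oriented directions of $N_j$ to $\G$, whose fibres are the orbits. Since the scattering relations agree, $g_1=g_2$ over $U$, and hence $\Lambda_1=\Lambda_2$ over $U$.

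Fix a Riemannian metric on $\G$. For a point of an orbit, let $\tau_j>0$ be the total angle through which the line $[g_{j*}V]$ has turned since the orbit entered. By Lemma~\ref{LemLambda}, $(g_j,\tau_j)$ is a diffeomorphism onto an open subset of $\G\times\R$. The line turns in the same sense for $j=1,2$, because the orbits begin over $U$.

Over $U$, the difference $\tau_1-\tau_2$ is continuous and takes values in $\pi\Z$. It vanishes on geodesics that stay in $U$, and every component of $U$ contains such geodesics. Hence $\tau_1=\tau_2$ over $U$. As every orbit also ends over $U$, the two diffeomorphisms $(g_j,\tau_j)$ have the same image. Thus
\[
\Phi=(g_2,\tau_2)^{-1}\circ(g_1,\tau_1)
\]
is a diffeomorphism which is the identity over $U$, and which is locally a contact equivalence. By the last assertion of Lemma~\ref{LemLambda} and continuity along the orbits, these two properties characterise $\Phi$. It therefore commutes with the reversal of directions, and descends to a contact equivalence between the bundles of lines of $N_1$ and $N_2$.

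Let $K$ be the set of points of $N_1$ that have no neighbourhood over which $\Phi$ maps fibres into fibres. It is a compact subset of $M_1$. By Proposition~\ref{PropKey} it is not strictly convex at any point, so it is empty by Lemma~\ref{LemPoint}. Thus $\Phi$ is the lift of a projective diffeomorphism $N_1\to N_2$ that is the identity on $U$. Its restriction to $M_1$ is the map $\phi$.
\end{proof}

It remains to prove Proposition~\ref{PropKey}, which takes two steps, and then the two lemmas.

\subsection*{Continuation of holomorphic first integrals}

Let $E\subset\C^2$ be a smooth totally real surface, let $e\in E$, and let $0\neq\xi\in T_eE$. A \emph{wedge} at $e$ in the direction $\xi$ is the part $\{s>0\}$ of a neighbourhood of $(e,\xi/|\xi|,0)$ in $\widehat E$. A function on $E$ \emph{extends in the direction} $\xi$ if, near $e$, it is the continuous boundary value of a holomorphic function on such a wedge. We use the edge-of-the-wedge theorem for smooth edges in the following form; see~\cite{Ai,BCT}, and~\cite{Ro} for continuity up to the edge.

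\begin{fact}\label{FactEOW}
If a smooth function on $E$ extends at $e$ in two linearly independent directions $\xi_+$ and $\xi_-$, then it extends at $e$ in every direction $a\xi_++b\xi_-$ with $a,b>0$.
\end{fact}

If $K$ is strictly convex at $o$, there is a chart centred at $o$ in which
\begin{equation}\label{NormalChart}
\text{the $x$-axis is a geodesic},\qquad K\subset\{y\geq c_0x^2\}\quad\text{for some }c_0>0.
\end{equation}

\begin{prop}\label{PropUCP}
Assume~\eqref{NormalChart}. Let $w$ be a smooth first integral defined near $P_0$. If $w$ is fibrewise holomorphic at all $z\notin K$ near $0$, then it is fibrewise holomorphic at all $z$ near $0$.
\end{prop}

\begin{proof}
Take $\Psi$ and $E$ as in Proposition~\ref{PropChart}, and write $w=w_E\circ\Psi$ on $P|_B$. Let $\tilde w$ be the holomorphic extension of $w$ to $(B\setminus K)\times\Dbar$. The plan is to move each fibre slightly in $\C^2$, so that its boundary lies in a region to which $w_E$ is known to extend, and then to apply the continuity principle.

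\medskip\noindent\emph{Step 1: extension near the tangent direction.}
Let $J(t)\in T_eE$ be the value of $V\Psi$ at the point $z=t$, $\zeta=1$, where $t$ is real and $e=\Psi(0,1)$. These points lie on one orbit, and $J(0)$ and $J'(0)$ are independent by Lemma~\ref{LemLambda}. For small $t_1>0$, the vector $J(0)$ is therefore a positive combination of the independent vectors $J(t_1)$ and $J(-t_1)$.

The points $z=\pm t_1$ are not in $K$; this is where strict convexity is used. By Proposition~\ref{PropChart}, the function $\tilde w\circ\Psi^{-1}$ extends $w_E$ in the directions $J(\pm t_1)$. By Fact~\ref{FactEOW}, $w_E$ extends in the direction $J(0)$. Pulling back by $\Psi$, we obtain a continuous function on a set
\[
\mathcal N=\{|z|<\eta\}\times\{\zeta\in\Dbar:|\zeta-1|<\eta\},
\]
which is holomorphic in the interior and equals $w$ on $\mathcal N\cap P$. For $z\notin K$ it agrees with $\tilde w$, since both are holomorphic in $\zeta$ and they have the same values on a boundary arc.

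We have thus defined $\tilde w$ on the open subset
\[
\U=\big((B\cap\{y<0\})\times\Dbar\big)\cup\mathcal N
\]
of $B\times\Dbar$. It is continuous, holomorphic on $\U\setminus P$, and equal to $w$ on $\U\cap P$. The function $W=\tilde w\circ\Psi^{-1}$ is holomorphic on the open set $\Omega=\Psi(\U\setminus P)\subset\C^2$.

\medskip\noindent\emph{Step 2: a family of discs with boundary in $\Omega$.}
For small $z$, small real $\eps$ and small $\delta\geq0$, consider the holomorphic discs
\[
f_{z,\eps,\delta}(\zeta)=\Psi(z,e^{-2\delta}\zeta)+i\delta\eps\,\partial_x\Psi(z,\zeta),\qquad\zeta\in\Dbar.
\]
Let $|\zeta|=1$. At $\delta=0$ the point $f_{z,\eps,\delta}(\zeta)$ lies in $E$, and its derivative in $\delta$ is $i(V+\eps\partial_x)\Psi$. The vector $(V+\eps\partial_x)\Psi$ is tangent to $E$ and close to $V\Psi$. By $(\ast)$ and Proposition~\ref{PropChart}(2),
\begin{equation}\label{Defb}
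f_{z,\eps,\delta}(\zeta)=\Psi\big(b(z,\eps,\delta,\zeta)\big),
\end{equation}
where $b\in B\times\Dbar$ is smooth up to $\delta=0$, lies in $B\times D$ for $\delta>0$, and lies in $P$ for $\delta=0$.

The point $b(z,\eps,0,\zeta)$ is the point of the orbit of $(z,\zeta)$, near $(z,\zeta)$, at which $V\Psi$ is parallel to $(V+\eps\partial_x)\Psi(z,\zeta)$. Let $t=t(z,\eps,\theta)$ be the time taken by the flow of $F$ to reach it. Modulo $V\Psi$ we have
\[
F(V\Psi)\equiv-F^\perp\Psi,\qquad \partial_x\Psi\equiv-\sin\theta\,F^\perp\Psi,
\]
by~\eqref{Bracket} and $F\Psi=0$. Hence $t=\eps\sin\theta+O(\eps^2)$, and $t=0$ whenever $\sin\theta=0$. Since $t$ is smooth, it follows that $t=\eps\sin\theta\,(1+O(\eps))$, uniformly in $z$ and $\theta$. The $y$-coordinate of $b(z,\eps,0,\zeta)$ is then
\begin{equation}\label{Height}
\im z+t\sin\theta+O(t^2)=\im z+\eps\sin^2\theta\,\big(1+O(\eps)\big).
\end{equation}

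Fix $\eps_0<0$ so small that the last factor in~\eqref{Height} is positive for $\eps_0\leq\eps\leq0$. The point $b(0,\eps_0,0,\zeta)$ lies over $\{y<0\}$ when $\zeta\neq1$, and it equals $(0,1)\in\mathcal N$ when $\zeta=1$. By compactness, there is a closed disc $B_1$ about $0$ such that $b(z,\eps_0,0,\zeta)\in\U$ for all $z\in B_1$ and $|\zeta|=1$. Choose $z_-\in B_1$ with $\im z_-<0$. By~\eqref{Height}, we also have $b(z_-,\eps,0,\zeta)\in\U$ for $\eps_0\leq\eps\leq0$. The set
\[
X=\big(B_1\times\{\eps_0\}\big)\cup\big(\{z_-\}\times[\eps_0,0]\big)
\]
is compact and connected. By~\eqref{Defb}, for all small $\delta>0$,
\begin{equation}\label{InOmega}
f_{z,\eps,\delta}(\partial D)\subset\Omega\qquad\text{for all }(z,\eps)\in X.
\end{equation}

\medskip\noindent\emph{Step 3: the continuity principle.}
Consider the Banach space of continuous maps $\Dbar\to\C^2$ that are holomorphic in $D$. Those that send $\partial D$ into $\Omega$ form an open subset, on which the functions
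\[
m_k(f)=\oint_{\partial D}W(f(\zeta))\,\zeta^k\,\dd\zeta,\qquad k\geq0,
\]
are holomorphic. The disc $f_{z_-,0,\delta}$ is contained in $\Omega$, and so are all nearby discs. By Cauchy's theorem, $m_k$ vanishes on a neighbourhood of $f_{z_-,0,\delta}$, and hence on the whole connected component containing it. By~\eqref{InOmega} this component contains $f_{z,\eps_0,\delta}$ for every $z\in B_1$. Therefore
\[
\oint_{\partial D}\tilde w\big(b(z,\eps_0,\delta,\zeta)\big)\,\zeta^k\,\dd\zeta=0.
\]
Let $\delta\to0$. The point $b(z,\eps_0,0,\zeta)$ is on the orbit of $(z,\zeta)$, so the integrand converges uniformly to $w(z,\zeta)\zeta^k$. Thus $w_-(z,\cdot)=0$ for all $z\in B_1$.
\end{proof}

\subsection*{From holomorphic discs to points}

The next lemma says that a holomorphic disc in the twistor space, whose boundary is tangent to the contact distribution and turns once, lies in a fibre. Its proof uses the classical fact, a form of Wirtinger's inequality, that a front of zero width has negative area.

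\begin{lemm}\label{LemArea}
Let $(c,\mu):\Dbar\to B\times\Dbar$ be smooth, and suppose that it maps $D$ holomorphically into the twistor space. Suppose that $\mu$ restricts to an orientation-preserving diffeomorphism of $\partial D$, and that the boundary curve is tangent to the contact distribution of $P$. Then $c$ is constant on $\partial D$.
\end{lemm}

\begin{proof}
The pullback of $\vartheta_1$ has type $(1,0)$, which means that $c_{\bar\zeta}=\mu\,\overline{c_\zeta}$. The Jacobian of $c$ is thus $(1-|\mu|^2)|c_\zeta|^2\geq0$. By Stokes' theorem, the signed area $\mathcal A=\frac1{2i}\oint\bar c\,\dd c$ is non-negative.

Parametrise $\partial D$ by the angle $\theta\in\R/\pi\Z$ for which $\mu=e^{2i\theta}$, and write $c=\sum_kc_ke^{2ik\theta}$. The contact condition says that $e^{-i\theta}\,\dd c/\dd\theta$ is real, that is,
\[
(k-1)\,c_{1-k}=k\,\overline{c_k}\qquad\text{for all }k.
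\]
In particular $c_1=0$, and
\[
\mathcal A=\pi\sum_kk|c_k|^2=\pi\sum_{k\geq2}\Big(k-\frac{k^2}{k-1}\Big)|c_k|^2=-\pi\sum_{k\geq2}\frac{k}{k-1}|c_k|^2 .
\]
Hence $c_k=0$ for $k\geq2$, and then for all $k\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropKey}]
Use a chart satisfying~\eqref{NormalChart}. Over the complement of $K$, the map $\Phi$ is the lift of a local diffeomorphism, so it acts on each fibre by a M\"obius transformation. By continuity it maps $P_0$ into a fibre. This map is an injective limit of M\"obius transformations, and is therefore a M\"obius transformation $m$. Centre the target chart at the image fibre, and orient it so that $m$ preserves $D$.

Let $\Psi'$ and $E'$ be given by Proposition~\ref{PropChart} for the target structure. The components of $\Psi'\circ\Phi$ are first integrals near $P_0$, and they are fibrewise holomorphic at the points near $0$ outside $K$. By Proposition~\ref{PropUCP}, $\Psi'\circ\Phi$ extends to a map $\Xi\in\Hol(B)^2$ for a small disc $B$. On the central fibre, $\Xi(0,\zeta)=\Psi'(0,m(\zeta))$.

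Since $\Phi$ is a contact equivalence, $\Phi_*V=aV+bF$, and $a>0$ near $P_0$. Writing $\zeta=e^{2i(\theta+ir)}$, we have on $P$
\[
\partial_r\Xi=iV\Xi=ia\,(V\Psi')\circ\Phi .
\]
By $(\ast)$, $\Xi$ lifts near $P_0$ to a smooth map $\widehat\Xi$ into $\widehat{E}'$, which equals $\widehat\Psi'\circ\Phi$ on $P$. Hence $(\widehat\Psi')^{-1}\circ\widehat\Xi$ is a smooth extension of $\Phi$ to a neighbourhood of $P_0$ in $B\times\Dbar$. At interior points it equals $(\Psi')^{-1}\circ\Xi$. The latter map is also defined near every point of $\{0\}\times D$, by Proposition~\ref{PropChart}(3).

After shrinking $B$, we have therefore extended $\Phi$ smoothly to $B\times\Dbar$, and the extension maps each disc $\{z\}\times D$ holomorphically into the target twistor space. The boundary of this disc is tangent to the contact distribution, because $P_z$ is. Its $\zeta$-component is $C^1$-close to $m$, so it is an orientation-preserving diffeomorphism of $\partial D$. By Lemma~\ref{LemArea}, $\Phi(P_z)$ lies in a fibre.
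\end{proof}

\subsection*{The jet at the boundary}

Lemma~\ref{LemJet} is the projective counterpart of the boundary determination of a metric~\cite{LSU}.

\begin{proof}[Proof of Lemma~\ref{LemJet}]
Let the collar be $\{y\geq0\}$. Geodesics that are graphs over the $x$-axis solve an equation $y''=A_j(x,y,y')$, where $A_j(x,y,p)$ is a cubic polynomial in $p$ which determines $[\nabla_j]$. Strict convexity means that $A_j(x,0,0)<0$. Give $y$ the weight $2$ and $p$ the weight $1$. Suppose that the Taylor series of $A_2-A_1$ in $(y,p)$ contains only terms of weight at least $m$, for all $x$. We shall remove the terms of weight $m$.

Fix $x_0$. Let $h(y,p)$ be the part of weight $m$ at $x_0$, and put $\kappa=-A_1(x_0,0,0)>0$. Under the rescaling $x=x_0+\eps t$, $y=\eps^2Y$, the equations become
\begin{equation}\label{Rescaled}
Y''=A_j(x_0+\eps t,\eps^2Y,\eps Y').
\end{equation}
Let $Y_j$ be the solution with $Y_j(-1)=0$ and $Y_j'(-1)=\kappa$. As $\eps\to0$, $Y_1$ converges to $Y_0=\frac\kappa2(1-t^2)$. By hypothesis, $Y_1$ and $Y_2$ return to the boundary at the same time $1+O(\eps)$ and with the same slope. Their difference $\Delta=Y_2-Y_1$ and its derivative thus vanish at both ends. For $m=0$ we have $\Delta''=h+O(\eps)$ with $h$ constant, so $h=0$. For $m\geq1$,
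\[
\Delta''=\eps^mh(Y_0,Y_0')+O(\eps^{m+1})+O(\eps)\big(|\Delta|+|\Delta'|\big).
\]
Gronwall's lemma gives $\Delta,\Delta'=O(\eps^m)$. Integrating against $1$ and $t$, we obtain
\begin{equation}\label{Moments}
\int_{-1}^1h(Y_0,Y_0')\,\dd t=\int_{-1}^1t\,h(Y_0,Y_0')\,\dd t=0.
\end{equation}
For $m=1$, $h$ is a multiple of $p$, and~\eqref{Moments} forces $h=0$.

Now let $m=2n$ or $m=2n+1$, with $n\geq1$. Since $h$ has degree at most three in $p$, it lies in the span of $y^n$ and $y^{n-1}p^2$, respectively of $y^np$ and $y^{n-1}p^3$. In each case the first monomial violates~\eqref{Moments}, so the solutions of~\eqref{Moments} form a space of dimension at most one. To find it, put
\[
\mathcal D=p\,\partial_y-\kappa\,\partial_p,\qquad H=y^{n+1}\ \text{ if }m=2n,\qquad H=y^{n+1}p\ \text{ if }m=2n+1.
\]
The operator $\mathcal D$ is differentiation along $Y_0$, and $H$ and $\mathcal DH$ vanish when $y=0$. So $\mathcal D^2H$ satisfies~\eqref{Moments}. It lies in the span above, and the coefficient of the second monomial is $n(n+1)\neq0$. Therefore $h=c(x_0)\mathcal D^2H$, where $c$ is a smooth function on the boundary.

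Define
\[
\chi_m(x,y)=\big(x,\,y+c(x)y^{n+1}\big)\ \text{ if }m=2n,\qquad \chi_m(x,y)=\big(x-c(x)y^{n+1},\,y\big)\ \text{ if }m=2n+1.
\]
In the rescaled variables, $\chi_m$ takes a graph $Y$ to the graph $Y+\eps^mc(x_0)H(Y,Y')+O(\eps^{m+1})$, where the error estimate also holds for derivatives. The right-hand side of~\eqref{Rescaled} for $j=1$ is $-\kappa+O(\eps)$, so it is changed by $\eps^mc(x_0)\mathcal D^2H+O(\eps^{m+1})$. Thus the equations of $\chi_{m*}[\nabla_1]$ and $[\nabla_2]$ differ only by terms of weight at least $m+1$. As $\chi_m$ is the identity to first order along the boundary, the hypothesis on the scattering relations is preserved, and we can iterate.

Since $\chi_m$ differs from the identity by $O(y^{n+1})$, the successive compositions converge as formal power series in $y$. Borel's lemma gives the diffeomorphism $\chi$.
\end{proof}

\subsection*{Existence of strictly convex points}

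For Riemannian metrics, Lemma~\ref{LemPoint} can be obtained from the convex functions constructed by curvature flow in~\cite{BGL}. We use a convex hull instead.

\begin{proof}[Proof of Lemma~\ref{LemPoint}]
We work in the union of $M$ and a thin exterior collar, so that geodesics leaving $M$ do not return. Call a closed set \emph{convex} if it contains every geodesic segment whose ends it contains. Then $M$ is convex. Let $C\subset M$ be the intersection of all closed convex sets containing $K$.

Suppose first that $C$ is strictly convex at a point $o$, with $\rho$ as in Definition~\ref{DefConvex}. We claim that $o\in K$, which proves the lemma in this case. Otherwise, choose a small closed coordinate disc $\overline B$ about $o$ that is disjoint from $K$. Adding $|z|^4$ to $\rho$, we may assume that $\rho>0$ on $C\cap\partial B$. If $B$ is small, $\rho$ has no local minimum along any geodesic in $B$. For $0<\eta<\min_{C\cap\partial B}\rho$, the set $C\setminus\{z\in B:\rho(z)<\eta\}$ is then closed and convex. It contains $K$ but not $o$, contrary to the definition of $C$.

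Suppose now that $C$ is not strictly convex at any point. We shall show that $C$ contains an entire geodesic, which is impossible because $M$ is non-trapping. Say that a geodesic $\gamma$ \emph{supports} $C$ at $o\in\gamma\cap C$ if, near $o$, the set $C$ lies on one closed side of $\gamma$. In a normal neighbourhood of $o$, the set $C$ is star-shaped about $o$. It therefore lies on one side of $\gamma$ throughout that neighbourhood, whose size can be taken independent of $o$.

Supporting geodesics exist. Indeed, take a small open coordinate disc disjoint from $C$ whose boundary meets $C$ at a point $o$. As $C$ is star-shaped about $o$, the geodesic $\gamma$ tangent to the disc at $o$ supports $C$ there. The set of times at which $\gamma$ supports $C$ is closed, by the uniformity just noted. It remains to show that this set is open.

Near a point of support, choose coordinates in which the lines $y=\text{const}$ are geodesics, $\gamma=\{y=0\}$, and $C\subset\{y\geq0\}$ in the square $|x|,|y|\leq\delta$. The geodesic equation $y''=A(x,y,y')$ then satisfies $|A(x,y,p)|\leq c_1|p|$ for $|p|\leq1$. It suffices to prove that $(a,0)\in C$ for $|a|\leq\delta$. Suppose that this fails, say for some $a>0$. As in the proof of Hopf's lemma, put
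\[
h(x)=\eta\,\big(e^{\nu x}-e^{-\nu a/2}\big),\qquad \nu>c_1,
\]
with $\eta>0$ small. On $C\cap\{|x|\leq a,\ |y|\leq\delta\}$, the function $y-h(x)$ is negative at the origin and positive on the boundary of the rectangle. It therefore attains its minimum $-\beta$ at an interior point. At that point $\rho=y-h(x)+\beta$ satisfies the conditions of Definition~\ref{DefConvex}, because
\[
A(x,y,h')-h''\leq(c_1-\nu)h'<0.
\]
This contradicts the assumption on $C$.
\end{proof}

\section{Non-rigidity}\label{NonRigidity}

\subsection{Trapped geodesics}

The following example is a version of a known Riemannian construction; see~\cite{Cr}.

\begin{exam}
Let $f$ be an even smooth function on $[-3,3]$, with $f=1$ on $[-2,2]$ and $f'>0$ on $(2,3]$. Let $b\geq0$ be a non-zero smooth function supported in $[-\frac12,\frac12]$. For $|a|<1$, consider the metric
\[
g_a=\dd r^2+f_a(r)^2\,\dd\omega^2,\qquad f_a(r)=f(r)+b(r-a),
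\]
on the annulus $[-3,3]\times\R/2\pi\Z$. The boundary is strictly convex.

Take a unit speed geodesic entering the annulus, with Clairaut constant $c=f_a^2\dot\omega$. If $|c|\geq1$ it stays in the region $|r|>2$, where the metrics coincide. If $|c|<1$ it crosses the annulus, and $\omega$ changes by $\int_{-3}^3c\,f_a^{-1}(f_a^2-c^2)^{-1/2}\,\dd r$, which does not depend on $a$. All the metrics $g_a$ therefore have the same scattering relation.

At every point an open set of directions leads to the boundary. By the argument of Example~\ref{ExMetric} below, a projective diffeomorphism between $g_a$ and $g_{a'}$ with differential the identity along the boundary is then an isometry. It preserves $r$ and the lengths of the circles $r=\text{const}$, so $a=a'$. Thus Theorem~\ref{ThmGlobal} fails without the non-trapping hypothesis.
\end{exam}

\subsection{General families of curves}

The scattering relation makes sense for any smooth family of curves with one curve through each point in each direction. The next example shows that the cubic form of $\lambda$ is essential. A similar freedom is present in Finsler geometry~\cite{ES}.

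\begin{exam}
Let $M$ be the flat disc. Let $\Theta$ be a contact diffeomorphism of $P$, different from the identity but $C^\infty$-close to it, and supported in a small ball over the interior of $M$. The images under $\Theta$ of the orbits are tangent to the contact distribution and transverse to the fibres. They are thus the lifts of a new family of curves, which has the same scattering relation as the straight lines.

Suppose that a diffeomorphism $\phi$, with differential the identity along $\partial M$, takes the straight lines to these curves. Then $\Theta^{-1}\circ\dd\phi$ is a contact equivalence of the flat disc with itself, equal to the identity over $\partial M$. By Lemma~\ref{LemLambda} it is the identity, so $\Theta$ is the lift of $\phi$. But $\Theta$ is the identity on an arc of every fibre, and a lift with this property is the identity. Hence no such $\phi$ exists.
\end{exam}

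\section{Further examples}\label{Examples}

We begin with the statement on cross-ratios.

\begin{proof}[Proof of Corollary~\ref{CorCrossRatio}]
The condition is clearly necessary. For $s$ in either boundary, let $e_s$ be the diffeomorphism sending a line at $s$ to the other end of its chord. If $f$ preserves cross-ratios, then $e_{f(s)}^{-1}\circ f\circ e_s$ is a projective map $P_s\to P_{f(s)}$. In particular $f$ is a diffeomorphism.

This projective map takes the tangent line at $s$ to the tangent line at $f(s)$. It is therefore induced by a unique linear map $\iota_s$ that extends $\dd f$. The map $\iota_s$ is determined by $\dd f$ and by the images of the lines joining $s$ to two other boundary points, so it depends smoothly on $s$. When a line at $s$ turns from a tangent direction towards the interior, the other end of its chord moves along the boundary in that same direction. This holds on both surfaces, so $\iota_s$ takes inward vectors to inward vectors.

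Thus $\iota$ is a boundary identification. It intertwines the scattering relations by construction, and Theorem~\ref{ThmGlobal} applies.
\end{proof}

\begin{exam}[The projective disc]
By the theorem of Chasles and Steiner, the cross-ratio $[t_1,t_2,t_3,t_4]_s$ on a conic does not depend on $s$. This property characterises the interior of a conic among \emph{all} simple projective surfaces. Indeed, if $M$ has the property, compose $e_s^{-1}$ for one fixed $s$ with a projective parametrisation of a conic. The resulting bijection preserves cross-ratios, so by Corollary~\ref{CorCrossRatio} it extends to a projective diffeomorphism. In particular $M$ is projectively flat.
\end{exam}

\begin{exam}[Metrics of either signature]\label{ExMetric}
Let $g_1$ and $g_2$ be Riemannian or Lorentzian metrics on a compact surface $M$, equal at the points of $\partial M$. Suppose that both are non-trapping with strictly convex boundary, and that they have the same scattering relation. Then they are isometric by a diffeomorphism fixing the boundary.

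Indeed, by Theorem~\ref{ThmGlobal} we may assume that they have the same unparametrised geodesics. The quadratic form
\[
h=\left|\frac{\det g_1}{\det g_2}\right|^{2/3}g_2
\]
is then a first integral of the geodesic flow of $g_1$; this is Painlev\'e's classical integral (see~\cite{TM}). It equals $g_1$ along $\partial M$, so $h(v,v)=g_1(v,v)$ whenever the geodesic tangent to $v$ reaches the boundary. Hence $h=g_1$. Thus $g_2=c\,g_1$ with $c^{-1/3}=1$, and $g_2=g_1$.
\end{exam}

\begin{exam}[Weyl structures]
A Weyl structure consists of a definite conformal class and a torsion-free connection preserving it. Its geodesics are the trajectories of a Gaussian thermostat. Consider two Weyl structures on a compact connected surface $M$ whose conformal classes agree along $\partial M$. Suppose that both are non-trapping with strictly convex boundary, and that they have the same scattering relation. Then they differ by a diffeomorphism fixing the boundary.

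Again we may assume that the two connections are projectively equivalent. In a chart, each conformal class is determined by its complex null line field, spanned by $\bar\partial+\mu_j\partial$ with $|\mu_j|<1$. This line field is parallel and hence geodesic, which means that $(\bar\partial+\mu_j\partial)\mu_j=q(z,\mu_j)$; compare~\cite{Me}. The difference $\nu=\mu_1-\mu_2$ therefore satisfies $|(\bar\partial+\mu_1\partial)\nu|\leq C|\nu|$ locally, and it vanishes on $\partial M$. Extend $\nu$ by zero across the boundary. By the similarity principle~\cite{Ve}, a solution of such an inequality with a non-isolated zero vanishes identically, so the conformal classes coincide. Two projectively equivalent connections that preserve the same conformal class are equal, by a theorem of Weyl.
\end{exam}

\end{document}
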